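\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\ord}{ord}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
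\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\xx}{\mathbf{x}}

\title{Toric degenerations of hypersurfaces in Grassmannians,\\ and smooth varieties that have none}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in every dimension at least two there are smooth complex projective varieties with no toric degeneration, even when the polarization is arbitrary and the toric fiber need not be normal. More precisely, for $k(n-k)\ge3$, a very general hypersurface of degree $d$ in the Grassmannian $\Gr(k,n)$ has a toric degeneration if and only if $d\le\delta$, where $\delta=k(n-k)+n-2$. For $d>\delta$, the least number of components in a degeneration to a reduced union of toric varieties is $d-\delta+1$. We construct optimal degenerations from block diagonal matching fields, and we prove their optimality using zero-cycles.
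\end{abstract}

\section{Introduction}\label{sec:intro}

Many questions about a projective variety $X$ become questions about polytopes and semigroups once $X$ has a toric degeneration. By this we mean a flat projective family over a curve in which one fiber is a toric variety, not necessarily normal, and every other fiber is isomorphic to $X$. Such families are central to the theory of Newton--Okounkov bodies \cite{An} and to the construction of integrable systems in \cite{HK}.

\medskip

There are by now many constructions. Gonciulea and Lakshmibai \cite{GL} and Caldero \cite{Ca} treated flag and Schubert varieties. Anderson \cite{An} obtained a toric degeneration from any valuation of full rank whose value semigroup is finitely generated, and Kaveh and Manon \cite{KM} related such valuations to prime cones of tropical varieties. For Grassmannians, Mohammadi and Shaw \cite{MoS} used the matching fields of Sturmfels and Zelevinsky \cite{SZ}. Clarke and Mohammadi \cite{CM} then proved that every $2$-block diagonal matching field gives a toric degeneration of $\Gr(k,n)$, and studied the restrictions of these degenerations to Schubert varieties; see also \cite{HO}.

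\medskip

Behind these constructions lies the {\em existence problem}: does every projective variety have a toric degeneration? A tropical form of it is posed in \cite{KM}, where one asks for an embedding whose tropicalization has a prime cone of maximal dimension. The strongest general result that we know is due to Kaveh, Manon and Murata \cite{KMM}. They show that every projective variety of dimension $q$ degenerates to a variety with a faithful action of a torus of dimension $q-1$. Anderson, K\"uronya and Lozovanu \cite{AKL} show that an ample divisor has a rational simplex among its Newton--Okounkov bodies, and obtain finite generation under an additional hypothesis on the flag. On the negative side, there are polarized curves none of whose value semigroups is finitely generated; see \cite{LM,IW}. These examples depend on the polarization. A smooth curve always has a toric degeneration, given by the Weierstrass semigroup of any of its points. To our knowledge, no smooth projective variety was known to have no toric degeneration at all.

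\medskip

In this work we show that the existence problem has a negative answer, and we determine exactly where existence fails among very general hypersurfaces in Grassmannians. Let $\tau(X)$ be the least number of components in a degeneration of $X$ to a reduced union of toric varieties. Let $k(n-k)\ge3$ and $\delta=k(n-k)+n-2$. Our main result, Theorem~\ref{thm:main}, states that
\[
\tau(X)=\max\{1,\ d-\delta+1\}\qquad\text{for a very general hypersurface $X\subset\Gr(k,n)$ of degree $d$.}
\]
For instance, a very general surface in $\PP^3$ has a toric degeneration if and only if its degree is at most five. The lower bound covers all polarizations and all degenerations, including those that come from no weight vector or valuation.

\medskip

For the upper bound we use the toric degenerations of \cite{CM}. We degenerate the Grassmannian by a matching field and restrict the family to a subvariety, and we identify a special fiber by comparing a spanning set of normal forms with a dimension count. For a hypersurface, the restricted family usually has a non-reduced special fiber. We therefore shift the weights so that they vanish on a Schubert line, move the hypersurface until it has the highest possible contact with this line, and adjoin explicit integral elements to the family. The use of normalization to obtain reduced limits is familiar from Knutson's work \cite{Kn}. For $k=1$ and $d\le\delta$ the degeneration is elementary and is of the kind considered in \cite{AKL}; we claim no novelty for that case.

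\medskip

For the lower bound we follow the points of a linear section as the variety degenerates. Using Fulton's specialization map \cite{Fu}, we show that a degeneration with $r$ toric components forces the top self-intersection of some ample divisor to be rationally equivalent to a cycle supported on at most $r$ points. We then bound the support of such a cycle by Mumford's method of differential forms \cite{Mu}, in the form that Voisin developed for universal hypersurfaces \cite{Vo94,Vo96}. Closely related statements are the rational inequivalence of distinct points on very general hypersurfaces of large degree \cite{Vo94,Vo96,CLS}, and Xu's theorem that a very general plane curve of degree $d$ meets every other curve in at least $d-2$ points \cite{Xu}. Our contribution is the link between such cycles and toric degenerations, together with the construction that attains the resulting bound.

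\medskip

The paper is organized as follows. In \S\ref{sec:prelim} we set up notation for degenerations, hypersurfaces and matching fields. In \S\ref{sec:lines} we adapt the weights of a matching field to a line (Lemma~\ref{lem:weights}) and put a general hypersurface in good position with respect to that line (Lemma~\ref{lem:contact}). In \S\ref{sec:construction} we construct the degenerations (Theorem~\ref{thm:construction}). In \S\ref{sec:obstruction} we prove the lower bound, and in Corollary~\ref{cor:valuations} we draw the consequences for valuations and initial ideals.

\section{Preliminaries}\label{sec:prelim}

We work over $\CC$ unless stated otherwise. Varieties are reduced and irreducible. We write $[n]=\{1,\dots,n\}$, and $\HS_R(s)$ is the Hilbert series of a graded algebra $R$. The group of $j$-cycles modulo rational equivalence is $\CH_j$.

\subsection{Degenerations}

A {\em toric variety} is a variety on which a torus acts with a dense orbit. We do not require normality. Toric varieties are rational, and $\Proj$ of a positively graded affine semigroup ring is toric.

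\begin{definition}\label{def:degeneration}
A {\em degeneration} of a projective variety $X$ is a flat projective morphism $\cX\to C$ to a smooth connected curve with a marked point $0$, such that the fiber over every other closed point is isomorphic to $X$. It is {\em toric} if the special fiber $X_0$ is a toric variety. It is {\em semi-toric} if $X_0$ is reduced and each irreducible component of $X_0$ is a toric variety. We let $\tau(X)$ be the infimum of the number of components of $X_0$ over all semi-toric degenerations.
\end{definition}

Thus $X$ has a toric degeneration if and only if $\tau(X)=1$. Our degenerations will arise as follows. Let $R$ be a positively graded algebra and give $t$ degree zero. Let $\cS\subset R[t^{\pm1}]$ be a $\CC[t]$-subalgebra, generated by finitely many homogeneous elements of positive degree, with $\cS[t^{-1}]=R[t^{\pm1}]$. Each graded piece $\cS_j$ is a finitely generated torsion-free $\CC[t]$-module, so it is free of rank $\dim R_j$. Hence $\Proj\cS\to\mathbb{A}^1$ is a degeneration of $\Proj R$, and
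\begin{equation}\label{eq:flat}
\HS_{\cS/t\cS}=\HS_R.
\end{equation}

\subsection{Grassmannians and their hypersurfaces}

Throughout we assume $k(n-k)\ge3$. Since $\Gr(k,n)\cong\Gr(n-k,n)$, we may and do assume $1\le k\le n-2$. We set
\[
q=k(n-k)-1\qquad\text{and}\qquad\delta=k(n-k)+n-2.
\]
For a $k$-subset $I\subset[n]$, let $P_I$ be the minor on the columns $I$ of a $k\times n$ matrix of variables $(x_{ij})$. These minors generate the Pl\"ucker algebra $\cA$, which we grade by $\deg P_I=1$. We have $\Gr(k,n)=\Proj\cA$, its Picard group is generated by $\cO(1)$, and its canonical bundle is $\cO(-n)$.

Fix $d\ge1$, and let $V=\cA_d$ and $N=\dim V$. Note that $N\ge\binom nk>q+1$. We choose a basis of $V$ consisting of products of minors. A non-zero form $F\in V$ defines a hypersurface $X_F\subset\Gr(k,n)$ of dimension $q$, whose hyperplane class we denote by $H$.

\begin{definition}
The form $F$, and the hypersurface $X_F$, are {\em generic} if the $N$ coefficients of $F$ are algebraically independent over $\QQ$.
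\end{definition}

The non-generic forms lie on countably many hypersurfaces of $V$, so a very general form is generic. A generic form lies in every non-empty Zariski open subset of $V$ defined over $\QQ$. In particular, generic hypersurfaces are smooth and irreducible.

\begin{lemma}\label{lem:pic}
If $X$ is a generic hypersurface of degree $d>\delta$, then $\Pic X=\ZZ H$.
\end{lemma}

\begin{proof}
For $q\ge3$, the Grothendieck--Lefschetz theorem says that $\Pic\Gr(k,n)\to\Pic X$ is an isomorphism. For $q=2$ the Grassmannian is $\PP^3$ and $d\ge6$. By the Noether--Lefschetz theorem the statement holds outside countably many proper subvarieties of $V$, and hence for at least one generic form. Any two generic forms differ by a field automorphism of $\CC$. This induces an isomorphism of schemes between the two hypersurfaces that preserves $\cO(1)$.
\end{proof}

\subsection{Matching fields}

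A {\em matching field} $\Lambda$ assigns a permutation $\sigma=\Lambda(I)\in S_k$ to each subset $I=\{j_1<\dots<j_k\}$ of $[n]$. The {\em tableau} of $I$ is the column that has $j_e$ in row $\sigma(e)$. It records the term
\[
\xx_{\Lambda(I)}=\operatorname{sgn}(\sigma)\,x_{\sigma(1)j_1}\cdots x_{\sigma(k)j_k}
\]
of $P_I$. Let $A_\Lambda$ be the algebra generated by these terms, each in degree one. An integer $k\times n$ matrix $M$ gives the variable $x_{ij}$ the weight $M_{ij}$. It {\em induces} $\Lambda$ if $\xx_{\Lambda(I)}$ is the unique term of lowest weight in $P_I$ for every $I$. We then write $w_I$ for this weight.

\begin{definition}
A matching field $\Lambda$ is {\em toric} if it is induced by a matrix and $\HS_{A_\Lambda}=\HS_{\cA}$. Equivalently, the minors form a SAGBI basis of $\cA$ for the weights of that matrix.
\end{definition}

For $0\le\ell\le n$, the {\em block diagonal} matching field $\cB_\ell$ takes the value $(12)$ on $I$ if $k\ge2$ and $|I\cap[\ell]|=1$, and the identity otherwise.

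\begin{theorem}[{\cite[Theorem 4.3]{CM}}]\label{thm:CM}
Every block diagonal matching field is toric.
\end{theorem}

The diagonal case $\ell=0$ is classical \cite[Theorem 14.11]{MS}. Any one value of $\ell$ suffices for Theorem~\ref{thm:main}.

Let $M$ be any matrix inducing a toric matching field $\Lambda$, and let $\cR_M\subset\cA[t^{\pm1}]$ be the $\CC[t]$-algebra generated by the elements $Q_I=t^{-w_I}P_I$. The substitution $x_{ij}\mapsto t^{M_{ij}}x_{ij}$ turns $Q_I$ into a polynomial in $t$ with constant term $\xx_{\Lambda(I)}$. Setting $t=0$ therefore gives a surjection from $\cR_M/t\cR_M$ onto $A_\Lambda$. By \eqref{eq:flat} it is an isomorphism:
\begin{equation}\label{eq:rees}
\cR_M/t\cR_M\cong A_\Lambda,\qquad Q_I\mapsto\xx_{\Lambda(I)}.
\end{equation}

\section{Matching field tableaux and Schubert lines}\label{sec:lines}

This section contains the two preparations for the construction in \S\ref{sec:construction}. The first concerns the weights, and the second concerns the position of the hypersurface.

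\subsection{Weights adapted to a line}

\begin{definition}
A $k$-subset $I$ is {\em free} for $\Lambda$ if some entry of its tableau occurs in the same row of no other tableau. Equivalently, some variable $x_{ij}$ divides $\xx_{\Lambda(I)}$ and no other generator of $A_\Lambda$.
\end{definition}

\begin{lemma}\label{lem:free}
Every block diagonal matching field has a free subset.
\end{lemma}

\begin{proof}
If $k\ne2$, then the last row of each tableau holds the largest element of the subset. So $[k]$ is the only subset whose tableau has $k$ in the last row. If $k=2$, then the tableaux are the increasing columns for the order $\ell+1\prec\dots\prec n\prec1\prec\dots\prec\ell$. The same argument applies to the two smallest elements of this order.
\end{proof}

From now on $\Lambda$ is a toric matching field with a free subset $I_1$. Write $I_1=K\cup\{i_1\}$ with $|K|=k-1$, and choose distinct $i_0,i_2\in[n]\setminus I_1$. We set
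\[
I_0=K\cup\{i_0\},\quad I_2=K\cup\{i_2\},\qquad a=P_{I_0},\quad b=P_{I_1},\quad c=P_{I_2}.
\]
Setting all other Pl\"ucker coordinates to zero defines a plane $\Sigma_2\subset\Gr(k,n)$ with homogeneous coordinates $a,b,c$. Let $\Sigma_1\subset\Sigma_2$ be the line $c=0$. Up to a permutation of $[n]$, both are Schubert varieties.

\begin{lemma}\label{lem:weights}
For each $m\ge1$ there is a matrix inducing $\Lambda$ for which
\[
w_{I_0}=w_{I_1}=0,\qquad w_{I_2}=m,\qquad w_I>m\ \text{ for all other } I.
\]
\end{lemma}

\begin{proof}
Adding a constant to a row or a column of a matrix does not change the matching field that it induces. Start with any matrix inducing $\Lambda$. Add a constant to each column $j\notin K$ so that $w_{K\cup\{j\}}$ equals $0$ for $j=i_0,i_1$, equals $m$ for $j=i_2$, and equals $m+1$ otherwise. Next, add an integer $\theta$ to every column $j\notin K$, and subtract $\theta$ from the first row. This adds $\theta(|I\setminus K|-1)$ to $w_I$. The weights of the subsets containing $K$ do not change, and all other weights exceed $m$ for large $\theta$.
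\end{proof}

\begin{example}\label{ex:weights}
Consider the diagonal matching field for $\Gr(2,4)$, with $I_0=13$, $I_1=12$ and $I_2=14$. Its tableaux, and weights as in Lemma~\ref{lem:weights}, are
\[
\begin{array}{c|cccccc}
\text{tableau}&\begin{matrix}1\\2\end{matrix}&\begin{matrix}1\\3\end{matrix}&\begin{matrix}1\\4\end{matrix}&\begin{matrix}2\\3\end{matrix}&\begin{matrix}2\\4\end{matrix}&\begin{matrix}3\\4\end{matrix}\\ \hline
w_I&0&0&m&m+1&2m+1&2m+2
\end{array}
\]
The Pl\"ucker relation has initial form $P_{14}P_{23}-P_{13}P_{24}$, in which the free variable $P_{12}$ does not occur.
\end{example}

\subsection{Lines of high contact}

For $1\le m\le d$, let $V_m\subset V$ be the space of forms whose restriction to $\Sigma_1$ is divisible by $b^m$. For $F\in V_m$ there are binary forms $g$ and $h$, of degrees $d-m$ and $d-1$, such that
\begin{equation}\label{eq:adapted}
F|_{\Sigma_2}\equiv b^m g(a,b)+c\,h(a,b)\pmod{c^2}.
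\end{equation}

\begin{definition}
A form $F\in V_m$ is {\em $m$-adapted} if $h(1,0)\ne0$ and $g$ is a non-zero scalar multiple of $\prod_{i=1}^{d-m}(b-\lambda_ia)$, where the $\lambda_i$ are distinct and non-zero.
\end{definition}

The $m$-adapted forms make up a non-empty open subset of $V_m$ defined over $\QQ$.

\begin{lemma}\label{lem:contact}
Let $1\le m\le\min\{d,\delta\}$. There is a non-empty open subset of $V$, defined over $\QQ$, all of whose members are $\GL_n$-translates of $m$-adapted forms.
\end{lemma}

\begin{proof}
By Chevalley's theorem it suffices to show that the action map $\GL_n\times V_m\to V$ is dominant. We find $F\in V_m$ such that its differential at $(1,F)$ is surjective, that is, $\mathfrak{gl}_nF+V_m=V$.

After permuting $[n]$ we may assume $I_0=[k]$, $i_0=1$ and $i_1=k+1$. The chart $a\ne0$ consists of the row spaces of the matrices $[\,\mathrm{Id}_k\mid Z\,]$, where $Z=(z_{ij})$ has size $k\times(n-k)$. We identify a form with its restriction to these matrices. Each $z_{ij}$ is a Pl\"ucker coordinate up to sign, so every polynomial in $Z$ of degree at most $d$ lies in $V$. The line $\Sigma_1$ is given by $z_{11}=s$ and $z_{ij}=0$ otherwise. Restriction to it identifies $V/V_m$ with $\CC[s]/(s^m)$.

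Translations of $Z$, and the addition of a multiple of one row or column of $Z$ to another, are induced by elements of $\GL_n$ that fix $a$. Write $F_{ij}=\partial F/\partial z_{ij}$. Then $\mathfrak{gl}_nF$ contains
\[
F_{ij}\ \ (\text{all } i,j),\qquad\sum_jz_{1j}F_{ij}\ \ (i\ge2),\qquad\sum_iz_{i1}F_{ij}\ \ (j\ge2).
\]
We take
\[
F=z_{11}^m+\sum_{(i,j)\ne(1,1)}z_{ij}\,\phi_{ij}(z_{11}),\qquad\deg\phi_{ij}<m.
\]
On $\Sigma_1$ the elements above restrict to $ms^{m-1}$, to all the $\phi_{ij}(s)$, and to $s\phi_{ij}(s)$ for the $n-2$ positions $(i,j)\ne(1,1)$ in the first row or column. At these $n-2$ positions let the $\phi_{ij}$ be $1,s^2,s^4,\dots,s^{2n-6}$. There remain $(k-1)(n-k-1)=\delta-2n+3$ positions, at which we place $s^{2n-4},s^{2n-3},\dots,s^{\delta-2}$. In both lists we replace each power $s^e$ with $e\ge m$ by zero. Modulo $s^m$ we obtain $s^{m-1}$ and every $s^e$ with $0\le e\le\delta-2$. These span $\CC[s]/(s^m)$ because $m\le\delta$.
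\end{proof}

\section{Degenerations of hypersurfaces from matching fields}\label{sec:construction}

We keep the notation of \S\ref{sec:lines}. In particular, $\Lambda$ is a toric matching field with a free subset.

\begin{theorem}\label{thm:construction}
Let $F$ be an $m$-adapted form of degree $d$ such that $X_F$ is a variety. Then $\Lambda$ gives rise to a semi-toric degeneration of $X_F$ over $\mathbb{A}^1$ with exactly $r=d-m+1$ components.
\end{theorem}

We first describe the family and the algebra that will be its special fiber. Scale $F$ so that $g=\prod_{i=1}^{r-1}(b-\lambda_ia)$, and put $\lambda_0=0$. Let $R=\cA/(F)$, and choose $M$ as in Lemma~\ref{lem:weights}. Let $\cS'$ be the image of $\cR_M$ in $R[t^{\pm1}]$. Define
\[
u_j=t^{-j}b^jg\quad(0\le j\le m),\qquad\cS=\cS'[u_1,\dots,u_{m-1}]\subset R[t^{\pm1}].
\]
The element $u_j$ has degree $r-1+j$. Note that $a=Q_{I_0}$, $b=Q_{I_1}$ and $\tilde c:=t^{-m}c=Q_{I_2}$. We use the symbols $a,b,\tilde c$ also for their images in $A_\Lambda$ under \eqref{eq:rees}.

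Let $A'\subset A_\Lambda$ be generated by the terms $\xx_{\Lambda(I)}$ with $I\ne I_1$. It contains $a$ and $\tilde c$. Since $I_1$ is free, $A_\Lambda=A'[b]$ is a polynomial ring in $b$ over $A'$. Take new variables $U_1,\dots,U_{m-1}$ with $\deg U_j=r-1+j$, and write $U_0=g(a,b)$. Let $B$ be the quotient of $A'[b,U_1,\dots,U_{m-1}]$ by the homogeneous relations
\begin{equation}\label{eq:relations}
bU_j=0\quad(0\le j<m),\qquad
U_iU_j=\begin{cases}g\,U_{i+j}&\text{if } i+j<m,\\-\tilde c\,h\,U_{i+j-m}&\text{if } i+j\ge m\end{cases}\quad(1\le i,j<m).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
We have $\cS[t^{-1}]=R[t^{\pm1}]$, so $\Proj\cS\to\mathbb{A}^1$ is a degeneration of $X_F$. By Lemma~\ref{lem:basis} below its special fiber is $\Proj B$. By Lemma~\ref{lem:components} this fiber is reduced and has $r$ components, all of them toric.
\end{proof}

It remains to prove the two lemmas.

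\begin{lemma}\label{lem:basis}
We have $\cS/t\cS\cong B$. Moreover, $B$ is a free $A'$-module with basis
\begin{equation}\label{eq:basis}
1,\ b,\ \dots,\ b^{r-1},\ U_1,\ \dots,\ U_{m-1}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:adapted}, the form $F-b^mg-ch$ is a combination of monomials, each divisible by $c^2$ or by a Pl\"ucker variable other than $a,b,c$. Such monomials have weight at least $m+1$. Dividing the equation $F=0$ by $t^m$, we find
\[
u_m\in-\tilde c\,h+t\cS'.
\]
In particular $u_m\in\cS$. Directly from the definition of the $u_j$, we have $bu_j=tu_{j+1}$ for $0\le j<m$. We also have $u_iu_j=gu_{i+j}$ if $i+j<m$, and $u_iu_j=u_mu_{i+j-m}$ if $i+j\ge m$. Modulo $t$ these are the relations \eqref{eq:relations}. So \eqref{eq:rees} and the assignment $U_j\mapsto u_j$ define a graded surjection $B\to\cS/t\cS$.

Next we show that \eqref{eq:basis} spans $B$. The relations for $U_iU_j$ show that $B$ is generated by $1,U_1,\dots,U_{m-1}$ as an $A'[b]$-module. Now $bU_j=0$, and $bU_0=bg$ is a monic polynomial of degree $r$ in $b$ that vanishes in $B$. Hence \eqref{eq:basis} spans $B$ over $A'$.

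The elements \eqref{eq:basis} have degrees $0,1,\dots,d-1$. So we have graded surjections
\[
\bigoplus_{j=0}^{d-1}A'(-j)\longrightarrow B\longrightarrow\cS/t\cS.
\]
On the other hand, \eqref{eq:flat} and the fact that $\Lambda$ is toric give
\[
\HS_{\cS/t\cS}(s)=(1-s^d)\HS_{\cA}(s)=(1-s^d)\HS_{A'[b]}(s)=(1+s+\dots+s^{d-1})\HS_{A'}(s).
\]
The two ends have the same Hilbert series, so both surjections are isomorphisms.
\end{proof}

\begin{lemma}\label{lem:components}
The scheme $\Proj B$ is reduced. It has $r$ irreducible components, and each is toric.
\end{lemma}

\begin{proof}
Put $g_0=g(a,0)$ and $h_0=h(a,0)$. Since $F$ is adapted, these are non-zero scalar multiples of $a^{d-m}$ and $a^{d-1}$. We regard $A'$ as a subring of $\CC[x_{ij}^{1/m}]$. In that ring, choose a scalar multiple $\xi$ of a monomial with
\[
\xi^m=-\tilde c\,h_0/g_0\in\CC^*\,a^{m-1}\tilde c.
\]
The monomial $\tilde c$ involves a variable from column $i_2$, and $a$ does not. This variable has exponent $1/m$ in $\xi$. Hence $1,\xi,\dots,\xi^{m-1}$ are linearly independent over $A'$.

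Define $A'$-algebra homomorphisms $\psi_0,\dots,\psi_{r-1}\colon B\to\CC[x_{ij}^{1/m}]$ by
\[
\psi_0(b)=0,\quad\psi_0(U_j)=g_0\xi^j,\qquad\text{and}\qquad\psi_i(b)=\lambda_ia,\quad\psi_i(U_j)=0\quad(1\le i<r).
\]
These formulas also hold for $U_0=g$, and they respect \eqref{eq:relations}. The maps are graded if $\xi$ is given degree one. Their images are generated by scalar multiples of monomials, so they are affine semigroup rings.

Suppose that $f(b)+\sum_{j=1}^{m-1}\alpha_jU_j$ lies in all the kernels, where $\alpha_j\in A'$ and $f$ is a polynomial over $A'$ of degree less than $r$. Applying $\psi_0$ gives $f(0)=0$ and $\alpha_j=0$ for all $j$. Applying the other maps gives $f(\lambda_ia)=0$. So $f$ has $r$ distinct roots in the domain $A'$, and $f=0$. By Lemma~\ref{lem:basis}, the homogeneous primes $\ker\psi_i$ therefore intersect in zero. None of them contains $a$. They are pairwise incomparable, since $b-\lambda_ia\in\ker\psi_j$ if and only if $i=j$. Thus $\Proj B$ is reduced and its components are the $r$ toric varieties $\Proj\psi_i(B)$.
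\end{proof}

Taking $m=\min\{d,\delta\}$, and using Theorem~\ref{thm:CM} and Lemmas~\ref{lem:free} and \ref{lem:contact}, we obtain the following.

\begin{corollary}\label{cor:upper}
For all $F$ in a non-empty open subset of $V$, which includes the generic forms, each block diagonal matching field gives a semi-toric degeneration of $X_F$ with $\max\{1,d-\delta+1\}$ components. For $d\le\delta$ this degeneration is toric.
\end{corollary}

\begin{example}
For $\Gr(2,4)$ we have $\delta=6$. With the choices of Example~\ref{ex:weights}, a general hypersurface of degree $2\le d\le6$ degenerates to the toric threefold in $\PP^5$ defined by
\[
P_{14}P_{23}-P_{13}P_{24}=0,\qquad U^d-P_{13}^{d-1}P_{14}=0,
\]
where $U$ is a scalar multiple of $U_1$.

For $\PP^3$, with coordinates $a,b,c,v$, we have $\delta=5$. A general sextic surface degenerates to the union of the plane $\Proj\CC[a,c,v]$ and the toric surface
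\[
\Proj\CC[a,\,c,\,v,\,a\xi,\,a\xi^2,\,a\xi^3,\,a\xi^4],\qquad\xi^5=a^4c.
\]
\end{example}

\section{Hypersurfaces with no toric degeneration}\label{sec:obstruction}

One might hope to improve Corollary~\ref{cor:upper} by using other weights, other embeddings, or families of a different kind. This leads back to the existence problem.

\begin{question}\label{question}
Does every smooth projective variety $X$ have a toric degeneration? If not, is $\tau(X)$ at least bounded in terms of $\dim X$?
\end{question}

The following theorem, already for $k=1$, gives a negative answer to both parts in every dimension $q\ge2$.

\begin{theorem}\label{thm:main}
Let $k(n-k)\ge3$ and $\delta=k(n-k)+n-2$. If $X\subset\Gr(k,n)$ is a generic hypersurface of degree $d$, then
\[
\tau(X)=\max\{1,\ d-\delta+1\}.
\]
In particular, $X$ has a toric degeneration if and only if $d\le\delta$.
\end{theorem}

\begin{proof}
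The upper bound is Corollary~\ref{cor:upper}. For the lower bound we may assume $d>\delta$. Consider a semi-toric degeneration with $r$ components. By Proposition~\ref{prop:specialization} below and Lemma~\ref{lem:pic}, a positive multiple of $H^q$ is rationally equivalent to a non-zero effective cycle supported on at most $r$ points. Proposition~\ref{prop:support} then gives $r\ge d-\delta+1$.
\end{proof}

\subsection{Zero-cycles from degenerations}

\begin{proposition}\label{prop:specialization}
Let $X$ be a smooth projective variety of dimension $q\ge1$. Suppose that $X$ has a degeneration whose special fiber is reduced, with rational irreducible components $X_1,\dots,X_r$. Then there are an ample line bundle $L$ on $X$, points $p_i\in X$ and positive integers $m_i$ such that
\[
c_1(L)^q\cap[X]=m_1[p_1]+\dots+m_r[p_r]\quad\text{in }\CH_0(X).
\]
\end{proposition}

\begin{proof}
Let $\cX\to C$ be the degeneration and let $C^*=C\setminus\{0\}$.

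\smallskip
\textbf{Step 1.} We trivialize the family over $C^*$. By the theory of Hilbert schemes, the scheme of isomorphisms from $X\times C^*$ to $\cX|_{C^*}$ over $C^*$ is a countable union of $C^*$-schemes of finite type. Their images cover the uncountable set of closed points of $C^*$, so one of them dominates $C^*$. Hence the generic fibers of the two families become isomorphic over a finite extension of $\CC(C)$. Replace $C$ by its normalization in this extension, mark a point over $0$, and shrink around that point. The special fiber does not change. So we may assume that
\[
\cX|_{C^*}\cong X\times C^*,
\]
that $C$ is affine, and that the point $0$ is cut out by a function $t$. By flatness $\cX$ is a variety, and each $X_i$ has dimension $q$.

Embed $\cX$ in a projective space over $C$, and let $\mathcal L=\cO_{\cX}(1)$. Since $X\times C$ is smooth, $\mathcal L|_{X\times C^*}$ extends to a line bundle $\mathcal M$ on $X\times C$. Let $L$ be the restriction of $\mathcal M$ to $X\times\{0\}$. It is numerically equivalent to the restrictions to the other fibers, so it is ample.

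\smallskip
\textbf{Step 2.} We compare the two families. Let $W\subset\cX\times_C(X\times C)$ be the closure of the graph of the isomorphism in Step 1. The projections $\alpha\colon W\to\cX$ and $\beta\colon W\to X\times C$ are projective, and they are isomorphisms over $C^*$. Put $\eta=c_1(\alpha^*\mathcal L)$. The class
\[
\beta_*(\eta^q\cap[W])-c_1(\mathcal M)^q\cap[X\times C]\in\CH_1(X\times C)
\]
vanishes on $X\times C^*$. So it is represented by a cycle on $X\times\{0\}$, by \cite[Proposition 1.8]{Fu}. We apply the Gysin map of the divisor $t=0$. This map commutes with proper push-forward and with first Chern classes. It kills cycles on the divisor itself, because the normal bundle is trivial; see \cite[Propositions 2.3 and 2.6]{Fu}. Writing $W_0$ for the special fiber of $W$, we get
\begin{equation}\label{eq:specialize}
c_1(L)^q\cap[X]=\beta_*(\eta^q\cap[W_0])\quad\text{in }\CH_0(X).
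\end{equation}

\smallskip
\textbf{Step 3.} We evaluate the right side. Since $X_0$ is reduced, the local ring of $\cX$ at the generic point of $X_i$ has maximal ideal $(t)$. It is thus a discrete valuation ring. So the rational map $\cX\dashrightarrow X\times C$ is defined at this point, and $\alpha$ is an isomorphism over a neighborhood of it. Hence exactly one component $W_i$ of $W_0$ dominates $X_i$. It is birational to $X_i$ and has multiplicity one in $W_0$.

Any other component $W'$ of $W_0$ has $\dim\alpha(W')<q$. Then $q$ general hyperplanes have no common point on $\alpha(W')$, so $\eta^q\cap[W']=0$. The class $\eta^q\cap[W_i]$ has degree $m_i=\deg X_i>0$. A resolution of $W_i$ is a smooth projective rational variety, so its group $\CH_0$ is $\ZZ$, by \cite[Example 16.1.11]{Fu}. It follows that all points of $W_i$ are rationally equivalent. Therefore $\beta_*(\eta^q\cap[W_i])=m_i[p_i]$ for any point $p_i\in\beta(W_i)$. Substituting in \eqref{eq:specialize} completes the proof.
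\end{proof}

\subsection{Zero-cycles on generic hypersurfaces}

We use K\"ahler differentials over $\QQ$. Recall that complex numbers are algebraically independent over $\QQ$ if and only if their differentials in $\Omega^1_{\CC/\QQ}$ are linearly independent. Let $X$ be a complex variety and $\omega\in H^0(X,\Omega^N_{X/\QQ})$. A closed point $p$ is a morphism $\Spec\CC\to X$, and we write $\omega(p)=p^*\omega\in\Omega^N_{\CC/\QQ}$. We call a closed point of $\Gr(k,n)$ {\em transcendental} if it lies on no proper closed subset defined over $\QQ$. Equivalently, its $q+1$ coordinates in a standard affine chart are algebraically independent over $\QQ$.

\begin{proposition}\label{prop:support}
Let $X\subset\Gr(k,n)$ be a generic hypersurface of degree $d$. Let $p_1,\dots,p_r$ be distinct points of $X$, with $r\ge1$. If $\sum_im_i[p_i]$ is an integer multiple of $H^q$ in $\CH_0(X)$, for some non-zero integers $m_i$, then $r\ge d-\delta+1$.
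\end{proposition}

\begin{proof}
Write $X=X_F$. We first reduce to the case where $p_1$ is transcendental. Choose $\gamma\in\GL_n(\CC)$ whose entries are algebraically independent over the field generated by the coefficients of $F$ and the affine coordinates of $p_1$. Since $\GL_n$ acts transitively, $\gamma p_1$ is transcendental. The coefficients of $F$ are algebraically independent over $\QQ(\gamma)$, and $\gamma$ acts on $V$ by an invertible linear map defined over this field. So $\gamma F$ is generic. We replace $F$ and the $p_i$ by their translates.

Suppose that $r\le d-\delta$. Let $E$ and $\varepsilon_p$ be as in Lemma~\ref{lem:bundle} below. Choose a product $f$ of $r-1$ linear forms that vanishes at $p_2,\dots,p_r$ and not at $p_1$. By that lemma, $E(1-r)$ is globally generated and $\varepsilon_{p_1}\ne0$. So there is a section $e$ of $E(1-r)$ with $\varepsilon_{p_1}((fe)|_{p_1})\ne0$. The image $\omega\in H^0(X,\Omega^N_{X/\QQ})$ of $fe$ satisfies
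\[
\sum_im_i\,\omega(p_i)=m_1\,\omega(p_1)\ne0.
\]
On the other hand, $H^q$ is represented by a zero-cycle supported on $X\cap\{P_{[k]}=0\}$. None of its points is transcendental, so $\omega(p)=0$ at each of them. This contradicts Lemma~\ref{lem:reciprocity}.
\end{proof}

Two lemmas were used. The first is a form of Mumford's principle \cite{Mu}, for which we include a direct proof.

\begin{lemma}\label{lem:reciprocity}
Let $X$ be a complex projective variety and $\omega\in H^0(X,\Omega^N_{X/\QQ})$. Then $[p]\mapsto\omega(p)$ defines a homomorphism $\CH_0(X)\to\Omega^N_{\CC/\QQ}$.
\end{lemma}

\begin{proof}
By pulling back to normalizations of curves in $X$, we may assume that $X$ is a smooth projective curve. We must show that $\sum_p\ord_p(f)\,\omega(p)=0$ for every non-constant $f\in\CC(X)$. It suffices to check this after evaluating on arbitrary derivations $\partial_1,\dots,\partial_N$ of $\CC$. Each $\partial_i$ extends uniquely to a derivation $D_i$ of $\CC(X)$ with $D_if=0$. Let
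\[
\varphi=\omega(D_1,\dots,D_N)\in\CC(X).
\]
We compute the residues of the ordinary meromorphic differential $\varphi\,df/f$. Near a point $p$, the form $\omega$ is a sum of terms $y_0\,dy_1\wedge\dots\wedge dy_N$ with $y_j\in\cO_{X,p}$. Such a term contributes $y_0\det(D_iy_j)$ to $\varphi$. Given a formal parameter $s$ at $p$, let $\partial_i^0$ be the derivation of $\CC((s))$ that applies $\partial_i$ to each coefficient.

\smallskip
\textbf{Case 1.} $e=\ord_p(f)\ne0$. Choose $s$ with $f=s^e$. Then $\partial_i^0$ and $D_i$ agree on $\CC(f)$, and hence on its finite extension $\CC(X)$. So $\varphi$ is regular at $p$, with value $\omega(p)(\partial_1,\dots,\partial_N)$. The residue is $e$ times this value.

\smallskip
\textbf{Case 2.} $f(p)=\mu\in\CC^*$. Choose $s$ with $f=\mu+s^e$, where $e\ge1$. The same reasoning gives
\[
D_i=\partial_i^0-\frac{\partial_i\mu}{e\,s^{e-1}}\,\frac{d}{ds}.
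\]
So the matrix $(D_iy_j)$ is the sum of a matrix over $\CC[[s]]$ and $s^{1-e}$ times a matrix over $\CC[[s]]$ of rank at most one. Its determinant has a pole of order at most $e-1$. Since $df/f$ vanishes to order $e-1$, the residue is zero.

\smallskip
The residue theorem now gives the claim.
\end{proof}

The second lemma adapts to Grassmannians the global generation argument used in \cite{Vo96}, which builds on ideas of Clemens and Ein.

\begin{lemma}\label{lem:bundle}
Let $X=X_F\subset\Gr(k,n)$ be a generic hypersurface of degree $d$. There are a vector bundle $E$ on $X$ and an $\cO_X$-linear map $E\to\Omega^N_{X/\QQ}$ with the following properties.
\begin{itemize}
\item[$(i)$] The bundle $E(-j)$ is globally generated for $j\le d-\delta-1$.
\item[$(ii)$] For a closed point $p\in X$, the induced linear map $\varepsilon_p\colon E|_p\to\Omega^N_{\CC/\QQ}$ is non-zero if and only if $p$ is transcendental.
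\end{itemize}
\end{lemma}

\begin{proof}
In this proof we regard $Y=\Gr(k,n)$ and the affine space $V$ as varieties over $\QQ$. Let $\cV$ be the kernel of the evaluation map $V\otimes\cO_Y\to\cO_Y(d)$. It has rank $N-1$ and determinant $\cO(-d)$. Its total space is the universal hypersurface
\[
\cU=\{(y,G)\in Y\times V:\ G(y)=0\},
\]
with projection $\rho\colon\cU\to Y$. Let $\mathcal E\subset\Omega^N_{\cU/\QQ}$ be the image of $\rho^*\Omega_Y^{q+1}\otimes\Omega_{\cU}^{N-q-1}$ under the wedge product. Since $\dim Y=q+1$, the exact sequence $0\to\rho^*\Omega^1_Y\to\Omega^1_{\cU}\to\rho^*\cV^*\to0$ gives
\[
\mathcal E\cong\rho^*\Big(\cO(-n)\otimes\textstyle\bigwedge^{N-1-q}\cV^*\Big)\cong\rho^*\Big(\cO(d-n)\otimes\bigwedge^q\cV\Big).
\]
The variety $X$ is the fiber of $\cU\to V$ over the complex point $F$. So there is a morphism of $\QQ$-schemes $\iota\colon X\to\cU$. We let $E=\iota^*\mathcal E$, with the map to $\Omega^N_{X/\QQ}$ given by pulling back forms.

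\smallskip
$(i)$ Since $n+q=\delta+1$, we have
\[
E(-j)\cong\Big(\cO(d-\delta-1-j)\otimes\textstyle\bigwedge^q(\cV(1))\Big)\Big|_X.
\]
So it suffices to show that $\cV(1)$ is globally generated. For $l,l'\in\cA_1$ and $G\in\cA_{d-1}$, the assignment $y\mapsto(l(y)\,l'-l'(y)\,l)\,G$ is a section of $\cV(1)$. The homogeneous ideal of a point is generated by linear forms, so these sections span every fiber.

\smallskip
$(ii)$ Let $z_1,\dots,z_{q+1}$ be the coordinates on a standard affine chart of $Y$ containing $p$, and let $v_1,\dots,v_N$ be the coordinates on $V$. Over this chart, $\mathcal E$ is generated by the forms
\[
dz_1\wedge\dots\wedge dz_{q+1}\wedge dv_{j_1}\wedge\dots\wedge dv_{j_{N-q-1}}.
\]
The map $\varepsilon_p$ sends such a form to the same expression in the complex numbers $z_i(p)$ and $v_j(F)$. If $p$ is not transcendental, then the differentials of the $z_i(p)$ are linearly dependent, and all these expressions vanish. If $p$ is transcendental, then these $q+1$ differentials are independent. The differentials of the $N$ numbers $v_j(F)$ are independent as well, because $F$ is generic. By the exchange lemma, some $N-q-1$ of the latter are independent together with the former. Hence $\varepsilon_p\ne0$.
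\end{proof}

\subsection{Valuations and initial ideals}

Let $L$ be an ample line bundle on $X$, with a non-zero rational section $\sigma_0$. Let $\nu\colon\CC(X)^*\to\ZZ^q$ be a surjective valuation for the lexicographic order that is trivial on $\CC$. Its {\em value semigroup} is
\[
\Gamma(L,\nu)=\{(j,\nu(\sigma/\sigma_0^j)):\ j\ge0,\ 0\ne\sigma\in H^0(X,L^{\otimes j})\}.
\]

\begin{corollary}\label{cor:valuations}
Let $X\subset\Gr(k,n)$ be a generic hypersurface of degree $d>\delta$.
\begin{itemize}
\item[$(i)$] No value semigroup $\Gamma(L,\nu)$ is finitely generated.
\item[$(ii)$] Let $J$ be the ideal of $X$ in any projective embedding and any coordinates. If an initial ideal $\operatorname{in}_w(J)$ is radical and generated by binomials and monomials, then it has at least $d-\delta+1$ minimal primes. In particular, no initial ideal of $J$ is toric.
\end{itemize}
\end{corollary}

\begin{proof}
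If $\Gamma(L,\nu)$ is finitely generated, then $X$ has a degeneration to $\Proj\CC[\Gamma(L,\nu)]$ by \cite[\S5]{An}; see also \cite{HK}. This contradicts Theorem~\ref{thm:main}. For $(ii)$, the minimal primes of a binomial ideal over $\CC$ are binomial and define toric varieties \cite{ES}. So the Gr\"obner degeneration given by $w$ is semi-toric, and Theorem~\ref{thm:main} applies again.
\end{proof}

Theorem~\ref{thm:main} also shows that the torus of dimension $q-1$ in \cite{KMM} is the largest possible in general, even for smooth varieties and with a free choice of polarization.

\begin{example}
Table~\ref{tab:delta} lists the threshold $\delta$ for small Grassmannians. For an explicit example, take the sextic surface in $\PP^3$ whose $84$ coefficients are the numbers $\exp(\sqrt p)$, where $p$ runs through the first $84$ primes. These numbers are algebraically independent by the Lindemann--Weierstrass theorem. So this smooth surface has $\tau=2$, and it has no toric degeneration.
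\end{example}

\begin{table}[ht]
\centering
\begin{tabular}{|c|ccccc|}
\hline
$k\backslash n$&4&5&6&7&8\\ \hline
1&5&7&9&11&13\\
2&6&9&12&15&18\\
3&&&13&17&21\\
4&&&&&22\\ \hline
\end{tabular}
\caption{The largest degree in which a generic hypersurface of $\Gr(k,n)$ has a toric degeneration.}
\label{tab:delta}
\end{table}

\begin{remark}
Two conditions in Definition~\ref{def:degeneration} are essential for the lower bound. The special fiber must be reduced, since every hypersurface in projective space degenerates to a multiple of a hyperplane. The other fibers must be isomorphic to $X$, since a pencil joins every such hypersurface to one defined by an irreducible binomial. Note also that our lower bound uses transcendental coefficients, and that the conclusion of Proposition~\ref{prop:specialization} is automatic when $\CH_0(X)=\ZZ$. So we do not decide Question~\ref{question} for smooth varieties defined over number fields, or for smooth Fano varieties.
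\end{remark}

\end{document}
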